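# A logarithmic bound for the secant defect of a smooth projective variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^N$ be a smooth nondegenerate complex $n$-fold whose secant variety is not $\mathbb P^N$. Zak's theorem on linear normality says that its secant defect satisfies $\delta\le n/2$. We prove $\delta\le 2\log_2 n+3$. Hence a smooth variety of codimension $c$ is linearly normal once its dimension exceeds $c+O(\log c)$, which is asymptotically optimal. The main tool is a Barth–Larsen theorem for the singular loci of hyperplane sections. For manifolds with quadratic entry loci, which include the base loci of special quadratic birational transformations, we also prove the classification conjecture of Ionescu and Russo for $\delta\ge5$.

## 1. Introduction

Throughout, $X\subset\mathbb P^N=\mathbb P(W)$ is a smooth irreducible nondegenerate complex projective variety of dimension $n$. We write $SX$ for its secant variety and $\delta=2n+1-\dim SX$ for its secant defect.

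### Previous results

Zak [Za], proving a conjecture of Hartshorne [Ha], showed that $\delta\le n/2$ if $SX\ne\mathbb P^N$. Equivalently, a smooth variety of codimension $c$ is linearly normal if $n\ge 2c-1$. Landsberg [La] gave a slight refinement. The largest known defect with $SX\neq\mathbb P^N$ is $8$, attained by the Cayley plane $\mathbf E^{16}\subset\mathbb P^{26}$. Lazarsfeld and Van de Ven [LV] asked whether larger defects occur. To my knowledge, no general bound of the form $\delta=o(n)$ was known.

More is known under extra hypotheses. One calls $X$ an *LQEL manifold* if two general points lie on a $\delta$-dimensional quadric contained in $X$. It is *QEL* if that quadric is the whole entry locus of a general point of $SX$. Russo [Ru] proved that $2^{\lfloor(\delta-1)/2\rfloor}$ divides $n-\delta$ for LQEL manifolds, and classified those with $\delta\ge n/2$. See also [Fu], [Na] and [Oh].

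Ionescu and Russo [IR2, Remark 3.8] conjectured that QEL manifolds with Picard group $\mathbb Z\,\mathcal O(1)$ are linear sections of homogeneous varieties. In particular they expected $\delta\le8$ except for quadrics. The base loci of special quadratic birational transformations are QEL. This underlies their classification by Staglianò [St] for base loci of dimension at most three, and by Fu and Hwang [FuH] for type $(2,1)$.

### New results

**Theorem A.** *Suppose $SX\ne\mathbb P^N$ and $\delta\ge2$. Let $(SX)^*$ be the dual variety of $SX$, and define $k$ by*
$$2k=\dim SX+\dim (SX)^*-(N-1).$$
*Then $k$ is an integer with $1\le k\le n-\delta$, and*
$$2^{\lfloor\delta/2\rfloor-1}\ \text{ divides }\ k .$$
*In particular $\delta\le 2\lfloor\log_2(n-\delta)\rfloor+3$.*

No assumption is made on the entry loci. For the Cayley plane, $2^{\lfloor\delta/2\rfloor-1}=k=n-\delta=8$.

**Corollary 1.** *A smooth nondegenerate variety of dimension $n$ and codimension $c\ge2$ is linearly normal if*
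$$n\ \ge\ c+2\lfloor\log_2(c-1)\rfloor+3 .$$

*Proof.* Otherwise it is an isomorphic projection of a nondegenerate $X'\subset\mathbb P^{n+c+1}$ with $\dim SX'\le n+c$. The defect of $X'$ satisfies $\delta\ge n-c+1$, so $n-\delta\le c-1$. Theorem A gives $n-c+1\le2\lfloor\log_2(c-1)\rfloor+3$, a contradiction. ∎

This improves Zak's range for every $c\ge11$. The leading term $c$ is optimal, since the Segre variety $\mathbb P^a\times\mathbb P^b$ with $a,b\ge2$ has a nontrivial isomorphic projection with $n=c+1$.

The main tool is the following theorem. For $Y\subset\mathbb P(W)$, let $\operatorname{Lk}Y$ be its preimage in the unit sphere of $W$. For $\xi\in W^*$, let $Y_\xi\subset X$ be the *contact locus*, the set of points at which $\xi$ vanishes on the embedded tangent space. A priori it may be singular or reducible.

**Theorem B.** *Let $Z\subset W^*$ be an irreducible closed cone of codimension $e$, and let $\Lambda$ be a field. For general $\xi\in Z$,*
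$$\sum_{j>e}\dim H^j(\operatorname{Lk}Y_\xi;\Lambda)\le1 .$$

For LQEL manifolds we obtain the sharp bound and a classification. Let $\mathbf S^{10}\subset\mathbb P^{15}$ be the spinor tenfold.

**Theorem C.** *An LQEL manifold with $\delta\ge5$ is, up to isomorphic projection, one of the following:*

1. *a quadric;*
2. *$\mathbf S$ or a smooth hyperplane section of it;*
3. *a smooth linear section of $\mathbf E$ of codimension at most $3$.*

*In particular, an LQEL manifold other than a quadric has $\delta\le8$.*

Consider a special quadratic birational transformation of $\mathbb P^M$ in the sense of [St, §1], with base locus of dimension $r$. The base locus is QEL with $\delta=2r+2-M$ [St, Proposition 1.4]. So whenever $M\le 2r-3$, it is one of the varieties of Theorem C.

We do not prove $\delta\le8$ for arbitrary smooth varieties with $SX\neq\mathbb P^N$, and we do not classify LQEL manifolds with $\delta\le4$.

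Several earlier ideas enter the proofs. Theorem B is modelled on the approach to Barth's theorem through the diagonal [FL]. The self-duality in Proposition 2 is analogous to Ein's [Ein]. Nash [Na] used a K-theoretic relation like ours in the LQEL case, where the topology of the entry locus is known in advance. The proof of Theorem C starts from Russo's induction on varieties of lines and is independent of §§2–4.

## 2. Proof of Theorem B

Let $\widehat X\subset W$ be the affine cone over $X$. Put $C=\widehat X\setminus\{0\}$, a manifold of dimension $d=n+1$.

For a constructible complex $\mathcal F$ of $\Lambda$-vector spaces, write $\mathcal F\in{}^pD^{\le s}$ if $\dim\operatorname{supp}\mathcal H^i(\mathcal F)\le s-i$ for all $i$. We use two standard results.

* **Artin vanishing** [BBD, 4.1.1]. If $a$ is an affine morphism, then $Ra_*$ preserves ${}^pD^{\le s}$.
* **Exactness of the Fourier–Sato transform** [KS, §3.7 and Proposition 10.3.18]. If $\mathcal F\in{}^pD^{\le s}$ is a $\mathbb C^*$-conic complex on $W$, then its transform $\mathcal F^\wedge$ is a conic complex on $W^*$ lying in ${}^pD^{\le s+\dim W}$. Its stalks are $\mathcal F^\wedge_\xi=R\Gamma_c(\{\operatorname{Re}\xi\le0\},\mathcal F)$.

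**Step 1: adding a boundary to $C\times C$.** Let $\overline W$ be the closed ball obtained from $W$ by adding the sphere at infinity. Embed $\widehat X\times\widehat X$ in $\overline W\times W$ by $(x,y)\mapsto(x,u)$, where $u=x+y$. Let $J$ be the closure. The map $u:J\to W$ is proper.

Near infinity write $x=z/t$, with $z\in\operatorname{Lk}X$ and $t>0$ small. Let $g$ be a holomorphic submersion defining $C$ near $z$. The condition $u-x\in\widehat X$ reads $g(z-tu)/t=0$. The left side extends smoothly to $t=0$, with value $-dg_z(u)$, which is a submersion in $u$. So near infinity $J$ is a manifold with boundary
$$\partial=\{(z,u): z\in\operatorname{Lk}X,\ u\in T_zC\}.$$

Put $M=(C\times C)\cup\partial$, an open subset of $J$. The involution $\iota(x,y)=(y,x)$ preserves $u$. It extends to $M$, and acts on $\partial$ by $(z,u)\mapsto(-z,u)$.

**Step 2: vanishing.** Let $P$ be the constant sheaf on $C\times C$, extended by zero to $\widehat X\times\widehat X$. It lies in ${}^pD^{\le2d}$. The addition map $a:\widehat X\times\widehat X\to W$ is affine and $\mathbb C^*$-equivariant. So $Ra_*P$ is conic and lies in ${}^pD^{\le 2d}$.

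By Step 1, the derived direct image of $P$ on $J$ is the constant sheaf on $M$, extended by zero. Hence $Ra_*P=R(u|_M)_!\Lambda$.

For a subset of $M$, let a subscript $\xi$ denote the part where $\operatorname{Re}\xi(u)\le0$. The stalk of $(Ra_*P)^\wedge$ at $\xi$ is then $R\Gamma_c(M_\xi,\Lambda)$. Since $\dim Z=\dim W-e$, for general $\xi\in Z$ we obtain
$$H^i_c(M_\xi)=0\qquad(i>2d+e).$$
The long exact sequence of the closed subset $\partial_\xi\subset M_\xi$ gives $\iota$-equivariant isomorphisms
$$H_c^{i-1}(\partial_\xi)\ \cong\ H^i_c\big((C\times C)_\xi\big)\qquad(i\ge 2d+e+2).\tag{1}$$

**Step 3: the left side of (1).** Project $\partial_\xi$ to $\operatorname{Lk}X$. Over $\operatorname{Lk}Y_\xi$ this is a complex vector bundle of rank $d$. Every other fibre is a closed half-space, which has no compactly supported cohomology. Therefore
$$H_c^{i-1}(\partial_\xi)\cong H^{i-1-2d}(\operatorname{Lk}Y_\xi).\tag{2}$$
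On $\partial_\xi$, the involution is part of the circle action $(z,u)\mapsto(e^{\sqrt{-1}\theta}z,u)$. So it acts as the identity on the groups in (1).

**Step 4: the right side of (1).** Put $C^-=\{x\in C:\operatorname{Re}\xi(x)\le0\}$ and $K=H_c^*(C^-)$. The complement of the closed subset $C^-\times C^-$ in $(C\times C)_\xi$ is the disjoint union of
$$\{(x,y):\ 0<\operatorname{Re}\xi(x)\le-\operatorname{Re}\xi(y)\}$$
and its image under $\iota$. Scaling $y$ exhibits this set as a product with $[1,\infty)$, so its compactly supported cohomology vanishes. Thus
$$H_c^*\big((C\times C)_\xi\big)=K\otimes K,$$
and $\iota$ exchanges the factors, with the usual signs.

Choose a homogeneous basis $\alpha_1,\alpha_2,\dots$ of $K$, with $\alpha_1$ of maximal degree. Suppose that some $\alpha_r\otimes\alpha_s$ with $(r,s)\ne(1,1)$ has degree at least $2d+e+2$. By symmetry we may assume $s\ne1$. Then $\alpha_1\otimes\alpha_s$ also has degree at least $2d+e+2$, and it is not fixed by $\iota$. This contradicts Step 3.

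So the groups in (1) have total dimension at most one. By (2), this proves Theorem B. ∎

## 3. The Hessian bundle

Assume $SX\ne\mathbb P^N$ and $\delta\ge2$. Let $\Sigma\subset W$ be the cone over $SX$; it has dimension $2d-\delta$. Let $Z\subset W^*$ be the cone over $(SX)^*$, and let $e$ be its codimension.

Choose a very general point $(p,\xi)$ of the conormal variety of $\Sigma$. Then $p$ is general in $\Sigma$, and Theorem B applies to $Y=Y_\xi$ for every prime field.

Let $b$ be the Hessian of $\xi|_\Sigma$ at its critical point $p$. Near $p$, the critical scheme of $\xi|_\Sigma$ is the fibre over $\xi$ of the map from the conormal variety to $Z$. By generic smoothness it is smooth of dimension $e$. Its tangent space is $\ker b$, so
$$e=2d-\delta-\operatorname{rank}b .$$
Thus $\operatorname{rank}b=2k$, with $k$ as in Theorem A. We have $k>0$, since otherwise $\xi$ would vanish on $\Sigma$. Putting $m=n-k$, we get
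$$e=2m+2-\delta.\tag{3}$$

Since $\delta>0$, the variety $SX$ is the union of the tangent spaces of $X$ [FH]. Hence
$$F=\{[z]\in X: p\in T_zC\}$$
is a nonempty closed subset of dimension $\delta-1$. By generic smoothness, the map $\tau:TC\to\Sigma$, $(z,v)\mapsto v$, is a submersion at every point of $\tau^{-1}(p)$.

**Proposition 2.** *The number $k$ is an integer. There are a smooth open subset $U\subset Y$ of pure dimension $m$ containing $F$, and a vector bundle $G$ of rank $k$ on $U$, such that $G^*\cong G(1)$ and there is an exact sequence*
$$0\to G|_F\to\mathcal O_F^{\,2k}\to G^*|_F\to0 .$$

*Proof.* Let $[z]\in F$. Choose a local parametrization $f:(\mathbb C^d,0)\to(C,z)$, and let $v_0$ satisfy $df_0(v_0)=p$. Put $\psi=\xi\circ f$. In these coordinates $\xi\circ\tau$ is the function
$$\Psi(s,v)=d\psi_s(v).$$
It is critical at $(0,v_0)$. So $d\psi_0=0$, that is, $[z]\in Y$. Also $v_0$ lies in the kernel of the Hessian $B=d^2\psi_0$. The Hessian of $\Psi$ at $(0,v_0)$ is the quadratic form
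$$(s,v)\longmapsto d^3\psi_0(v_0,s,s)+2B(s,v).\tag{4}$$
It is the pullback of $b$ under the surjection $d\tau$, so it has rank $2k$.

We claim that $d^3\psi_0$ vanishes on $\ker B$. Let $v\in\ker B$ be close to $v_0$, and put $p'=df_0(v)$. At $(0,v)$, the function $\Psi$ is critical and $\tau$ is a submersion. So $\xi$ vanishes on $T_{p'}\Sigma$. The arc
$$\frac{f(tv)-f(-tv)}{2t}=p'+\frac{t^2}{6}\,d^3f_0(v,v,v)+\cdots$$
lies in $\Sigma$ and is a holomorphic function of $t^2$. Hence $d^3f_0(v,v,v)\in T_{p'}\Sigma$, and so $d^3\psi_0(v,v,v)=0$. This holds on an open subset of $\ker B$, which proves the claim.

By the claim, the first term of (4) vanishes for $s\in\ker B$. So (4) has rank $2\operatorname{rank}B$, and $k=\operatorname{rank}B$.

Near $(0,v_0)$, the critical scheme of $\Psi$ is the preimage under $\tau$ of that of $\xi|_\Sigma$. It therefore has dimension $2d-2k$. It maps to the critical scheme of $\psi$, with fibres $\ker d^2\psi_s$ of dimension at most $d-k$. So the critical scheme of $\psi$ has dimension at least $d-k$ at $0$. Its tangent space is $\ker B$, so it is smooth of dimension $d-k$ there.

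Let $U\subset Y$ be the open set over which the critical scheme of $\xi|_C$ is smooth of dimension $d-k$. We have shown that $F\subset U$. For $[z]\in U$, the Hessian $B_z$ on $T_zC$ has rank $k$. Put
$$G_{[z]}=T_zC/\ker B_z .$$
Since $B_{\lambda z}=\lambda^{-1}B_z$, the Hessian is a nondegenerate form on $G$ with values in $\mathcal O(-1)$. Thus $G^*\cong G(1)$.

Finally, let $[z]\in F$. The subspace $T_zC\subset T_p\Sigma$ is the image under $d\tau$ of the vectors $(0,v)$. By (4), it is isotropic for $b$ and meets $\ker b$ in $\ker B_z$. So $G|_F$ is a maximal isotropic subbundle of the trivial bundle with fibre $T_p\Sigma/\ker b$. This gives the exact sequence. ∎

## 4. Proof of Theorem A

Put $q=\lfloor\delta/2\rfloor-1$ and $A=Y\setminus U$. Let $h$ be the hyperplane class.

**Step 1: $\dim A<m-q$.** Let $m'=\dim Y\ge m$. By (3), $2m'\ge e$. Since $H^{2m'+1}(\operatorname{Lk}Y;\Lambda)\ne0$, Theorem B shows that this group is one-dimensional and that
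$$H^j(\operatorname{Lk}Y;\Lambda)=0\qquad(e<j\le 2m').\tag{5}$$
By the Gysin sequence, $H^{2m'}(Y;\mathbb Q)$ is one-dimensional, and multiplication by $h$ is injective on $H^i(Y;\mathbb Q)$ for $e\le i\le2m'-2$. As $2(m-q)\ge e$, we get
$$H^{2(m-q)}(Y;\mathbb Q)=\mathbb Q\,h^{m-q}.$$

Choose a closed subvariety $F'\subset F$ of dimension $q$. It is compact and lies in the manifold $U$. So it has a Poincaré dual in $H_c^{2(m-q)}(U;\mathbb Q)$. Let $\alpha$ be the image of this class in the cohomology of $Y$.

The value of $\alpha h^q$ on the fundamental class of $\overline U$ is $\deg F'\ne0$. So $\alpha$ is a nonzero multiple of $h^{m-q}$. By construction $\alpha|_A=0$. Hence $h^{m-q}|_A=0$, which forces $\dim A<m-q$.

In particular $\dim Y=m$. By Terracini's lemma, $Y$ contains the entry locus of $p$, which has dimension $\delta$. So $m\ge\delta$, that is, $k\le n-\delta$.

**Step 2: $H^{2i}(U;\mathbb Z)=\mathbb Z h^i$ for $0\le i\le q$.** The set $U$ is connected, since $Y$ has only one component of dimension $m$. For $1\le a\le2q$ and any prime field, consider the exact sequence
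$$H^{2m-a}(\operatorname{Lk}A)\to H_c^{2m+1-a}(\operatorname{Lk}U)\to H^{2m+1-a}(\operatorname{Lk}Y).$$
The first group vanishes because $\dim_{\mathbb R}\operatorname{Lk}A\le 2m-2q-1$. The last vanishes by (3) and (5). By Poincaré duality, $H_a(\operatorname{Lk}U;\Lambda)=0$.

This holds for every prime field, so $H^a(\operatorname{Lk}U;\mathbb Z)=0$ for $1\le a\le2q$. The Gysin sequence gives the assertion.

**Step 3: integrality.** The space $U$ has the homotopy type of a finite complex. Let $\eta=[\mathcal O(1)]-1$ in its topological K-group $K^0(U)$. By the Atiyah–Hirzebruch spectral sequence [AH], the graded pieces of the skeleton filtration of $K^0(U)$ are subquotients of the groups $H^{2i}(U;\mathbb Z)$, and $\eta^i$ represents $h^i$.

By Step 2, there are therefore *integers* $a_0,\dots,a_q$ such that $[G]-\sum a_i\eta^i$ vanishes on the $2q$-skeleton. Hence, in cohomological degrees at most $2q$,
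$$\operatorname{ch}G=\sum_{i=0}^q a_i\,(\exp h-1)^i .$$

On $F$, Proposition 2 gives $(1+\exp h)\operatorname{ch}G=2k$. Also $h^q\neq0$ in $H^*(F;\mathbb Q)$, since $\dim F\ge q$. Writing $t=\exp h-1$, we obtain in $\mathbb Q[t]/(t^{q+1})$
$$\sum_{i=0}^q a_it^i=\frac{2k}{2+t}=k\sum_{i=0}^q\Big(-\frac t2\Big)^i .$$
So $k=(-2)^qa_q$. This proves Theorem A. ∎

## 5. LQEL manifolds: the numerical restriction

For an LQEL manifold with $\delta\geq1$, put $\kappa(X)=n-\delta$. It vanishes only for quadrics. For general $x\in X$ we use the following notation:

* $L_x(X)\subset\mathbb P(T_xX)$ is the scheme of lines in $X$ through $x$, which is smooth;
* $II_x$ is the second fundamental form;
* $\pi_x$ is the projection from the embedded tangent space $\mathbb T_x$, whose image has dimension $\kappa(X)$.

We need three known results.

**(F1)** [Ru, Theorem 2.3 and its proof]. Suppose $\delta\ge3$. Then $\operatorname{Pic}X=\mathbb Z\,\mathcal O(1)$. The variety $L_x(X)$ is QEL of defect $\delta-2$, its secant variety is $\mathbb P(T_xX)$, and $\kappa(L_x(X))=\kappa(X)/2$. The rational maps $II_x$ and $\pi_x$ have the same image. Each component of a general fibre of $II_x$ is $\mathbb P(T_xQ)$, for a smooth $\delta$-dimensional quadric $Q\ni x$ in the corresponding fibre of $\pi_x$.

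**(F2)** [IR2, Proposition 1.3 and Theorem 2.3]. If $X$ is QEL, the general fibre of $\pi_x$ is a single quadric. If also $SX=\mathbb P^N$, then $X$ is linearly normal.

**(F3)** [Ru, Theorem 2.1], [IR1, Theorem 2.2]. A linearly normal LQEL manifold either has Picard group $\mathbb Z\,\mathcal O(1)$ and is Fano of index $(n+\delta)/2$, or is one of the following: $\nu_2(\mathbb P^n)$, its projection from the span of some $\nu_2(\mathbb P^s)$, a Segre variety $\mathbb P^a\times\mathbb P^b$, or a hyperplane section of one. Among these exceptions, only rational normal scrolls have $SX=\mathbb P^N$.

We also use an elementary remark. Suppose that, near $x$, the variety $X$ is cut out as a scheme by quadrics. Then $L_x(X)$ is the base scheme of $II_x$. Indeed, write the quadrics as $l_i+q_i$ in affine coordinates centred at $x$. Both schemes are defined by $l_i=q_i=0$.

**Lemma 3.** *If $X$ is LQEL with $\delta\ge3$, the quadrics of $II_x$ cut out $L_x(X)$ as a scheme near its general point.*

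*Proof.* Write $T=T_xX$, $\phi=II_x$ and $\kappa=\kappa(X)$. Let $V=T_xQ$ be as in (F1). On $V$ we have $\phi(v)=\theta(v)w$, where $\theta$ is a nondegenerate quadratic form and $w$ is a general point of the cone $\overline{\phi(T)}$. Let $T'$ be the tangent space of that cone at $w$; it has dimension $\kappa+1$.

By generic smoothness, $\phi(v,T)=T'$ for every $v\in V$ with $\theta(v)\ne0$. So each $v\in V$ induces a map $T/V\to T'/\mathbb Cw$ between $\kappa$-dimensional spaces. It depends linearly on $v$, and its determinant is a nonzero multiple of $\theta^{\kappa/2}$.

At a nonzero isotropic $v$, this map therefore has corank at most $\kappa/2$. Since $\phi(v,V)=\mathbb Cw$, the rank of $d\phi_v$ is at least $\kappa/2+1$. This number is the codimension of $L_x(X)$, and $[v]\in L_x(X)$. ∎

The next lemma is a canonical class computation of the kind used in [ESB].

**Lemma 4.** *Suppose a system of quadrics has smooth base scheme of pure codimension $c\ge2$. Suppose it defines a dominant map to $\mathbb P^{2c-2}$ whose general fibre is a linear space $\mathbb P(V_w)$. Then, over a general line in $\mathbb P^{2c-2}$, the spaces $V_w$ extend to a subbundle $V$ of the trivial bundle with $\deg V=-c$.*

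*Proof.* Let $r=\dim V_w$, so that the source is $\mathbb P^{r+2c-3}$. On the blow-up of the base scheme, let $H$ and $h$ be the hyperplane classes of source and target. The exceptional divisor has class $2H-h$.

The preimage of a general line is smooth and irreducible, and equals $\mathbb P(V)$. By adjunction its canonical class is
$$-(r+2c-2)H+(c-1)(2H-h)+(2c-3)h=-rH+(c-2)h .$$
It also equals $-rH-(\deg V+2)h$. ∎

**Proposition 5.** *Let $B\subset\mathbb P$ be a QEL manifold of defect $\varepsilon\ge1$, with $SB=\mathbb P$ and $k:=\kappa(B)\ge1$. Suppose $B$ is the base scheme of a system of quadrics $\phi$, which defines a dominant map to $\Pi=\mathbb P^{2k}$ whose general fibre is a linear space. Then $k\le2$.*

*Proof.* We have $\dim B=k+\varepsilon$ and $\operatorname{codim}B=k+1$. The general fibre $\mathbb P(V_w)$ has dimension $\varepsilon+1$. Let $\widetilde{\mathbb P}\subset\mathbb P\times\Pi$ be the blow-up along $B$, with exceptional divisor $E$.

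Suppose first that $B$ is a rational normal scroll. Its quadrics are the $2\times2$ minors of a $2\times(k+2)$ matrix, and they map $\widetilde{\mathbb P}$ onto $\operatorname{Gr}(2,k+2)$. The map to $\Pi$ factors through a finite linear projection of this Grassmannian. Since its general fibre is irreducible, the Grassmannian has degree one. So $k=1$.

By (F2) and (F3), we may now assume that $B$ has Picard group $\mathbb Z\,\mathcal O(1)$ and index $k/2+\varepsilon$. Fix a general $b\in B$. Then $L_b(B)$ is the base scheme of $II_b$. It has pure codimension $c=k/2+1$ in $\mathbb P(T_bB)$.

The fibre $E_b$ maps isomorphically onto a linear subspace $\Pi_b\cong\mathbb P^k$ of $\Pi$. Under this identification, $II_b$ is induced by the restriction of $\phi$ to the affine tangent space $\widehat T_b$. For general $w\in\Pi_b$, the intersection $\mathbb P(V_w)\cap B$ is a smooth quadric through $b$. So $II_b$ dominates $\Pi_b$, with general fibre $\mathbb P(V'_w)$, where
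$$V'_w=(V_w\cap\widehat T_b)/\mathbb Cb .$$

Let $g$ be the rational map $w\mapsto V_w$ from $\Pi$ to the Grassmannian, and let $\ell\subset\Pi_b$ be a general line.

*Claim. The map $g$ is regular at every $w\in\ell$, and $V_w\not\subset\widehat T_b$ for every $w\in\ell$.*

Granting the claim, $d\phi_b$ gives an exact sequence of bundles on $\ell$:
$$0\to V'\to V/\mathbb Cb\to\mathcal O_\ell(-1)\to0 .$$
Since $g$ is regular along $\ell$, the degree of $V$ on $\ell$ equals its degree on a general line of $\Pi$. Lemma 4 for $\phi$ gives $\deg V=-(k+1)$. Lemma 4 for $II_b$ gives $\deg V'=-(k/2+1)$. Hence $k+1=k/2+2$, and $k=2$.

It remains to prove the claim. The restriction of $g$ to $\Pi_b$ extends outside a subset of codimension two; we still write $V_w$ for its values. They satisfy $b\in\mathbb P(V_w)$ and $\mathbb P(V_w)\times\{w\}\subset\widetilde{\mathbb P}$. It suffices to prove both assertions at a general point $w$ of each prime divisor $D\subset\Pi_b$.

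*The second assertion.* Suppose $V_w\subset\widehat T_b$ along $D$. The pairs $([v],w)$ with $w\in D$ and $[v]\in\mathbb P(V_w/\mathbb Cb)$ form a family of dimension $k-1+\varepsilon=\dim\mathbb P(T_bB)$.

If $\phi(v)\ne0$ for a general pair, then $w=II_b(v)$. So $II_b$ maps $\mathbb P(T_bB)$ into $D$, which is false.

Otherwise each $[v]$ gives a line $\lambda\subset B$ through $b$, with $\lambda\times\{w\}\subset E$. Then $w$ is spanned by a section of the subbundle $N_{B/\mathbb P}(-2)|_\lambda\subset\mathcal O_\lambda^{2k+1}$. Since $b$ is general, $N_{\lambda/B}=\mathcal O(1)^{\dim L_b(B)}\oplus\mathcal O^c$. The normal bundle sequence gives
$$h^0\big(N_{B/\mathbb P}(-2)|_\lambda\big)=h^1\big(N_{\lambda/B}(-2)\big)=c .$$
So the pairs form a family of dimension at most $\dim L_b(B)+c-1<\dim\mathbb P(T_bB)$. This is again a contradiction.

*The first assertion.* Let $J\subset\widetilde{\mathbb P}$ be the closed set where the fibres over $\Pi$ have local dimension greater than $\varepsilon+1$. It has codimension at least two. Indeed, a divisorial component of $J$ would map to a subset of codimension at least two in $\Pi$, and so would miss the preimage of a general line. But $\widetilde{\mathbb P}$ has Picard number two, so the class of a prime divisor not dominating $\Pi$ is a positive multiple of the hyperplane class of $\Pi$.

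Suppose $g$ is not regular at a general $w\in D$. By Zariski's main theorem, the fibre of the graph of $g$ over $w$ is connected and of positive dimension. It contains $V_w$. Hence $\mathbb P(V_w)\times\{w\}\subset J$.

Since $b$ is general, the points $(b,w)$ sweep out a divisor of $E$ contained in $J$. By the codimension bound, each component of this divisor is a component of $J$, and the general $(b,w)$ lies on no other component of $J$. Hence $\mathbb P(V_w)\times\{w\}\subset E$. Then $\mathbb P(V_w)\subset B$, so $V_w\subset\widehat T_b$, which we have excluded. ∎

**Corollary 6.** *If $X$ is LQEL with $\delta\ge5$ and is not a quadric, then $n-\delta\in\{4,8\}$.*

*Proof.* Put $X_1=L_x(X)$ and $B=L_y(X_1)$, for general $x$ and $y$. By (F1), $B$ is QEL of defect $\delta-4$, its secant variety fills the ambient space, and $k=\kappa(B)=\kappa(X)/4$.

By Lemma 3 and the remark before it, $B$ is the base scheme of the second fundamental form of $X_1$ at $y$. Now $X_1$ has codimension $2k+1$ and $\kappa(X_1)=2k$. So this form defines a dominant map to $\mathbb P^{2k}$. Its general fibre is a single linear space, by (F1) and (F2). Proposition 5 gives $k\le 2$. ∎

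## 6. Proof of Theorem C

We may assume that $X$ is linearly normal [Ru, Proposition 1.3] and is not a quadric.

If $n-\delta=4$, then $n/2<\delta<n$. The only such LQEL manifolds with $\delta\ge5$ are $\mathbf S$ and its hyperplane section [Ru, Corollary 3.1].

Assume from now on that $n-\delta=8$. Fix a general $x$, and put $T=T_xX$ and $X_1=L_x(X)$. By (F1)–(F3), $X_1$ is a linearly normal prime Fano manifold of dimension $\delta+2$, index $\delta$ and codimension $5$. It therefore has coindex $3$ and genus $7$. By Mukai's theorem [Mu], [BKM], such a manifold is a transverse linear section of $\mathbf S$. So
$$X_1=\mathbf S\cap\mathbb P(T),$$
where $T\subset\Delta=\mathbb C^{16}$ has codimension $t=8-\delta$. In particular $0\le t\le3$.

We recall some standard facts ([ESB], [Za, Chapter III], [Ot]).

* The variety $\mathbf S$ is arithmetically Cohen–Macaulay and is defined by ten quadrics $\phi:\Delta\to R=\mathbb C^{10}$.
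* The blow-up of $\mathbb P(\Delta)$ along $\mathbf S$ is a projective bundle $\mathbb P(\mathcal S)$ over a smooth quadric $\mathbf Q^8\subset\mathbb P(R)$. Here $\mathcal S\subset\Delta\otimes\mathcal O$ is a spinor bundle of rank $8$, and $H^1(\mathcal S(1))=0$.
* Each $\mathbb P(\mathcal S_w)\cap\mathbf S$ is a smooth six-dimensional quadric. So $\phi$ does not vanish identically on any subspace of $\mathcal S_w$ of dimension at least $5$.
* The Cayley plane $\mathbf E$ is the closure of $\{[1:s:\phi(s)]\}$ in $\mathbb P(\mathbb C\oplus\Delta\oplus R)$.

The blow-up of $\mathbb P(T)$ along $X_1$ maps onto $\mathbf Q$, with fibres $\mathbb P(\mathcal V_w)$, where $\mathcal V_w=\mathcal S_w\cap T$. Let $\mathbf Q^\circ$ be the open set where $\dim\mathcal V_w=\delta$. Its complement has codimension at least two, because the blow-up is irreducible. So does the preimage of the complement, by the Picard number argument in Proposition 5. Hence
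$$H^0(\mathbf Q^\circ,\mathcal V^*)=T^*,\qquad T/\mathcal V\cong\Delta/\mathcal S\ \text{ on }\mathbf Q^\circ.\tag{6}$$

We will repeatedly use the following observation.

$(*)$ *If a quadric $Q\subset X$ contains $x$ and a point $y\notin\mathbb T_x$, then $Q$ is smooth at $x$.*

Otherwise the line $xy$ would lie in $Q$, and hence in $\mathbb T_x$.

**Step 1: $II_x=\phi|_T$.** The quadrics of $II_x$ vanish on $X_1$. So $II_x=\pi\circ\phi|_T$ for a linear surjection $\pi$ from $R$ onto the normal space at $x$. The image of $II_x$ has dimension $8$, so $\pi$ is generically finite on $\mathbf Q$.

For general $y\in X$, the quadric through $x$ and $y$ has tangent space $\mathcal V_w$ at $x$, for some $w=\rho(y)$. This defines a dominant rational map $\rho:X\dashrightarrow\mathbf Q$ with $\pi\circ\rho=\pi_x$.

Let $y\notin\mathbb T_x$ be a point where $\rho$ is regular. Let $Q$ be a limit of the quadrics through $x$ and $y'$, as $y'\to y$. By $(*)$, $Q$ is smooth at $x$, and $T_xQ\subset\mathcal S_{\rho(y)}$. Since $\delta\ge5$, $\phi$ does not vanish on $T_xQ$. So some tangent line to $Q$ at $x$ is not in $Q$, and $Q$ has nonzero second fundamental form at $x$. The span of $Q$ is not contained in $\mathbb T_x$, so $II_x$ is nonzero on $T_xQ$. Therefore $\pi$ does not kill the line $\rho(y)$.

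Since $\operatorname{Pic}X=\mathbb Z\,\mathcal O(1)$, the set $X\cap\mathbb T_x$ has codimension at least two. It follows that $\rho^*\mathcal O(1)=\pi_x^*\mathcal O(1)=\mathcal O_X(1)$. By linear normality, $\rho$ is given by ten independent linear forms. On a general quadric through $x$, these are multiples of the forms defining $\pi_x$. So they vanish on $\mathbb T_x$. Hence $X$ has codimension ten, and we may take $\pi$ to be the identity.

Choose coordinates $(a,u,r)$ on $W=\mathbb C\oplus T\oplus R$ such that $x=[1:0:0]$ and $X$ is given near $x$ by $a=1$, $r=\phi(u)+O(|u|^3)$.

For $w_0\in\mathbf Q^\circ$, choose $v\in\mathcal V_{w_0}$ with $\phi(v)\ne0$. The map $\operatorname{Bl}_xX\dashrightarrow\mathbf Q$ induced by $\pi_x$ is a submersion at $[v]$, because its restriction to the exceptional divisor is. This has two consequences.

* For general $w$, there is a unique quadric $Q_w$ of our family through $x$ with tangent space $\mathcal V_w$.
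* Over each $w_0\in\mathbf Q^\circ$ there is a point $y\notin\mathbb T_x$ that lies on every limit of the $Q_w$ as $w\to w_0$. By $(*)$, every such limit is smooth at $x$, and its span is not contained in $\mathbb T_x$.

**Step 2: the spans of the quadrics.** Regard $w\in\mathbf Q$ as a line in $R$. For general $w$, the span of $Q_w$ is $\mathbb P(\mathbb C\oplus\mathcal W_w)$, where
$$\mathcal W_w=\{(u,r)\in T\oplus w:\ u\equiv\sigma_w(r)\bmod\mathcal V_w\}.$$
Here $\sigma$ is a rational section of $(T/\mathcal V)(1)$.

A pole of $\sigma$ in $\mathbf Q^\circ$ would give a limit whose span lies in $\mathbb T_x$. So $\sigma$ is regular on $\mathbf Q^\circ$. By (6) and Hartogs' theorem, it extends to a section of $(\Delta/\mathcal S)(1)$ on $\mathbf Q$. Since $H^1(\mathcal S(1))=0$, it lifts to a linear map $\alpha:R\to\Delta$. Thus
$$\mathcal W_w=\{(u,r)\in T\oplus w:\ u-\alpha r\in\mathcal S_w\}.$$

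**Step 3: the equations of the quadrics.** The quadric $Q_w$ has second fundamental form $\phi|_{\mathcal V_w}$ at $x$. So its equation in its span, with values in the line $w$, has the form
$$\big(a+\beta_w(u,r)\big)\,r=\phi(u-\alpha r),\qquad\beta_w\in\mathcal W_w^* .$$
A pole of $\beta$ in $\mathbf Q^\circ$ would give a limit that is singular at $x$. So $\beta\in H^0(\mathbf Q^\circ,\mathcal W^*)$. By (6) and the sequence
$$0\to\mathcal O(1)\to\mathcal W^*\to\mathcal V^*\to0,$$
$\beta$ is the restriction of a linear form on $T\oplus R$.

The quadrics $Q_w$ sweep out a dense subset of $X$. Therefore the injective linear map
$$(a,u,r)\longmapsto\big(a+\beta(u,r),\ u-\alpha r,\ r\big)$$
sends $X$ into $\mathbf E$. The image has codimension $t\le3$ in $\mathbf E$, and its span has codimension $t$ in $\mathbb P^{26}$.

By the Barth–Larsen theorem, $H^{2i}(\mathbf E;\mathbb Z)=\mathbb Zh^i$ for $i\le3$. Cut $\mathbf E$ successively by $t$ independent hyperplanes containing $X$. Inductively, the $i$-th section has codimension $i$ and class $h^i$. So it is irreducible and reduced, and it spans the intersection of the hyperplanes. The last section is therefore $X$. This proves Theorem C. ∎

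## References

[AH] M. Atiyah, F. Hirzebruch, *Vector bundles and homogeneous spaces*, Proc. Sympos. Pure Math. 3 (1961).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BKM] A. Bayer, A. Kuznetsov, E. Macrì, *Mukai models of Fano varieties*, preprint (2025).

[Ein] L. Ein, *Varieties with small dual varieties, I*, Invent. Math. 86 (1986).

[ESB] L. Ein, N. Shepherd-Barron, *Some special Cremona transformations*, Amer. J. Math. 111 (1989).

[FH] W. Fulton, J. Hansen, *A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings*, Ann. of Math. 110 (1979).

[FL] W. Fulton, R. Lazarsfeld, *Connectivity and its applications in algebraic geometry*, Lecture Notes in Math. 862 (1981).

[Fu] B. Fu, *Inductive characterizations of hyperquadrics*, Math. Ann. 340 (2008).

[FuH] B. Fu, J.-M. Hwang, *Special birational transformations of type (2,1)*, arXiv:1501.04410.

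[Ha] R. Hartshorne, *Varieties of small codimension in projective space*, Bull. Amer. Math. Soc. 80 (1974).

[IR1] P. Ionescu, F. Russo, *Conic-connected manifolds*, J. Reine Angew. Math. 644 (2010).

[IR2] P. Ionescu, F. Russo, *Varieties with quadratic entry locus, II*, Compos. Math. 144 (2008).

[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[La] J. M. Landsberg, *On degenerate secant and tangential varieties and local differential geometry*, Duke Math. J. 85 (1996).

[LV] R. Lazarsfeld, A. Van de Ven, *Topics in the Geometry of Projective Space*, Birkhäuser, 1984.

[Mu] S. Mukai, *Biregular classification of Fano 3-folds and Fano manifolds of coindex 3*, Proc. Nat. Acad. Sci. USA 86 (1989).

[Na] O. Nash, *K-theory, LQEL manifolds and Severi varieties*, arXiv:1308.0949.

[Oh] M. Ohno, *On degenerate secant varieties whose Gauss maps have the largest images*, Pacific J. Math. 187 (1999).

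[Ot] G. Ottaviani, *Spinor bundles on quadrics*, Trans. Amer. Math. Soc. 307 (1988).

[Ru] F. Russo, *Varieties with quadratic entry locus, I*, Math. Ann. 344 (2009).

[St] G. Staglianò, *On special quadratic birational transformations whose base locus has dimension at most three*, arXiv:1205.5523.

[Za] F. L. Zak, *Tangents and Secants of Algebraic Varieties*, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.
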